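\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rb}{\overline{R}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
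\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{A Hodge-theoretic Jacquet-Langlands correspondence for unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $G$ and $G'$ be the unitary groups of two hermitian spaces of even dimension $n\ge4$ over a CM field. Suppose that the spaces have the same signatures and are definite at some real place, but differ at some finite places. Let $\pi$ be a cohomological automorphic representation of $G$ that is Steinberg at those places, and $\pi'$ its transfer to $G'$.

We prove that $\pi$ and $\pi'$ cut out isomorphic rational Hodge structures in the cohomology of the two Shimura varieties. The isomorphism is Galois equivariant on $\ell$-adic cohomology for all $\ell$, over one finite extension of the reflex field. This extends to every even rank the theorems of Ribet and of Ichino and Prasanna for $\GL_2$.

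The isomorphism is the restriction of a theta class on the Shimura variety of the sum of the two spaces. To see that the restriction is nonzero we need character twists of the standard $L$-function of $\pi$ that do not vanish at the center. We produce them by means of congruences and Selmer groups.

\medskip
\noindent 2020 MSC Classification: 11G18, 11F27, 11F67, 14C30

\section{Introduction}

Let $G$ and $G'$ be inner forms of one another, with Shimura varieties $X$ and $X'$. The trace formula matches the automorphic representations of the two groups, but it provides no map between the cohomology of $X$ and that of $X'$. One would like a map that respects the geometric structures on these spaces.

For unitary groups, Helm \cite{He} constructed such maps from cycles in characteristic $p$, when $G$ and $G'$ agree at the finite places. His idea has been taken much further by Helm, Tian and Xiao \cite{HTX}, by Xiao and Zhu \cite{XZ}, and recently by van den Hove \cite{vdH} and by van Hoften and Sempliner \cite{vHS}. These constructions take place at a prime $p$, and compare groups that agree at the finite places away from $p$. They do not see the Hodge structure on Betti cohomology.

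If instead $G$ and $G'$ agree at infinity, then $X$ and $X'$ have the same dimension and reflex field, and the Tate conjecture predicts a correspondence between them in characteristic zero. The first instance is Ribet's isogeny between the Jacobian of a Shimura curve and the new part of the Jacobian of a modular curve \cite{Ri}. For curves, Faltings' isogeny theorem settles the matter. In higher dimension an isomorphism of Galois representations is not known to imply anything about rational Hodge structures.

Ichino and Prasanna \cite{IP} overcame this for inner forms of $\GL_2$. They showed that the Jacquet-Langlands correspondence between quaternionic Shimura varieties is induced by a Hodge class, which is Galois invariant if one grants a conjecture of Kottwitz. Their proof rests on the exceptional isogeny from $\mathrm{SU}(2,2)$ to $\mathrm{SO}(4,2)$ and on triple product periods. We know of no published result of this kind for stable representations of unitary groups of higher rank.

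In this paper we treat unitary groups in any even number $n\ge4$ of variables. (For odd $n$, two hermitian spaces with the same signatures are similar, and have the same unitary group.) Let $V$ and $V'$ be non-isomorphic spaces with the same signatures, positive definite at some real place. Let $\pi$ be a cohomological automorphic representation of $\U(V)$ that is a twist of the Steinberg representation wherever $V$ and $V'$ differ, and let $\pi'$ be its transfer to $\U(V')$. Our main result (Theorem~\ref{thm:JL}) is that
\begin{quote}
\emph{the parts of the cohomology of $X$ and $X'$ belonging to $\pi$ and $\pi'$ are isomorphic as rational Hodge structures, by a map that is Galois equivariant for every $\ell$ over a fixed finite extension of the reflex field.}
\end{quote}
The other signatures, the weight of $\pi$, and its ramification at other places are arbitrary. No assumption is made about $L$-values or about the images of Galois representations. The theorem also allows certain other discrete series in place of the Steinberg representation.

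As in \cite{IP}, we map $X\times X'$ to the Shimura variety $Y$ of $V\oplus V'$. We lift a character to $\U(V\oplus V')$ from a third unitary group in $n$ variables. Using poles of $L$-functions in the manner of Bergeron, Millson and M{\oe}glin \cite{BMM}, we show that this lift cuts out a piece of rank one in the cohomology of $Y$ in degree $2\dim X$ (section~\ref{sec:double}). Its restriction to $X\times X'$ is a nondegenerate tensor, provided that two twisted central $L$-values of degree $n$ are nonzero (section~\ref{sec:cohomology}).

The existence of such twists is the main difficulty. Jiang and Zhang \cite{JZ} obtain nonvanishing character twists for $n\le4$, and for larger $n$ only conditionally. We proceed in two steps. In section~\ref{sec:congruences} we show that the central value is nonzero when two Selmer groups vanish. The idea of deforming a nontempered form to obtain Selmer classes is due to Bella\"iche and Chenevier \cite{BC} and to Skinner and Urban \cite{SU}. We work on a definite group and carry a period along with the deformation, so that neither a sign nor an Eisenstein series intervenes. In section~\ref{sec:selmer} we make the Selmer groups vanish by twisting, adapting the method of Mazur and Rubin \cite{MR2}. A parity obstruction is removed by raising the level at an inert prime, a device familiar from \cite{BD}.

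We do not prove that our Hodge classes are algebraic, or absolute Hodge. Our method also needs a hypothesis at the places where $V$ and $V'$ differ: some character twist must change the local root number there.

\section{Basic definitions and properties}\label{sec:basic}

Let $F$ be a CM field, $F^+$ its maximal totally real subfield, $c$ the complex conjugation, and $\A$ the adeles of $F^+$. Extend each real place $\tau$ of $F^+$ to an embedding of $F$ in $\CC$. We write $[G]=G(F^+)\backslash G(\A)$. All hermitian spaces in theta correspondences will have even dimension. If $V$ has dimension $m$, let $\eps(V_v)$ be $1$ or $-1$ according as $(-1)^{m/2}\det V$ is or is not a norm at $v$.

Fix an even integer $n\ge4$, and integers $\lambda_{\tau,1}\ge\dots\ge\lambda_{\tau,n}$ for each $\tau$. Let $\xi$ be the representation of $\prod_\tau\GL_n$ of highest weight $\lambda$. A \emph{parameter of weight $\lambda$} is a cuspidal automorphic representation $\Pi$ of $\GL_n(\A_F)$, with $\Pi^c\cong\Pi^\vee$, whose Langlands parameter at $\tau$ is
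$$\bigoplus_{i=1}^n(z/\bar z)^{\lambda_{\tau,i}+(n+1)/2-i}.$$
We call these powers the exponents of $\Pi_\tau$. Such a $\Pi$ is tempered \cite{Ca}. A character $\alpha$ of $[\U(1)]$ twists representations of unitary groups through the determinant, and twists parameters through $z\mapsto\alpha(z/z^c)$. We write $\pi\alpha$ and $\Pi\alpha$ for these twists.

Let $\eps(\Pi_v)$ be the root number of $\Pi$ above a place $v$ of $F^+$, computed with a nontrivial character of $\A_F/(F+\A)$. It is a sign, and $\eps(\Pi_v^\vee)=\eps(\Pi_v)$. It equals $1$ if $v$ splits, or if $v$ is real and all the exponents have the same sign. If $v$ is inert it is $(-1)^f$, where $f$ is the conductor exponent of $\Pi_v$. (See \cite{GGP}.) We write $\eps(\Pi)$ for the product of these signs.

\begin{theorem}[\cite{Mok}, \cite{KMSW}]\label{thm:class}
Let $\Pi$ be a parameter and $V$ a hermitian space of dimension $n$. The discrete automorphic representations of $\U(V)$ with weak base change $\Pi$ are the restricted products $\bigotimes\pi_v$ with each $\pi_v$ in the $L$-packet of $\Pi_v$. Each has multiplicity one.

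At a real place the packet consists of all discrete series with the infinitesimal character of $\xi_\tau$. At a finite place it is nonempty if $\eps(V_v)=1$. If $\Pi_v$ is square integrable, it has exactly one member for each $V_v$.
\end{theorem}

From the same sources we use that a discrete automorphic representation is tempered if its base change is a sum of tempered cuspidal representations. Only generic parameters are involved in these statements. The results on which they were conditional are now supplied by \cite{AGIKMS} and \cite{HD}.

Now let $V$ have dimension $n$ and signatures $(r_\tau,s_\tau)$. Assume that $s_\tau=0$ for some $\tau$, and that $d=\sum r_\tau s_\tau$ is positive; in particular $F^+\ne\QQ$. Write $V_\tau=V_\tau^+\oplus V_\tau^-$, and let $h(z)$ act by $1$ on $V_\tau^+$ and by $z/\bar z$ on $V_\tau^-$. This is a Shimura datum for $G=\U(V)$. Its Shimura variety $X$ is a tower of projective varieties of dimension $d$, over a reflex field $E$ that depends only on the signatures.

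Let $\pi$ be an automorphic representation of $G$ with base change $\Pi$. Let $L\subset\CC$ be a number field over which $\xi$ and $\pi_f$ have models; we enlarge $L$ whenever convenient. Put
$$M(\pi)=\Hom_{G(\A_f)}\bigl(\pi_f,H^d(X,\xi^\vee)\bigr).$$
This is a rational Hodge structure of weight $d$ with an action of $L$, and $\Gal(\overline\QQ/E)$ acts on $M(\pi)\otimes\QQ_\ell$ for every $\ell$. A \emph{morphism} of such objects is an $L$-linear map respecting all these structures. By Matsushima's formula and Theorem~\ref{thm:class},
\begin{equation}\label{eq:matsushima}
M(\pi)\otimes_L\CC=\bigoplus_I H^d(\fg,K;I\otimes\xi^\vee),
\end{equation}
where $I$ runs over the discrete series packet, and each summand is a line. We write $\pi_I=I\otimes\pi_f$. The conjugates of $\Pi$ under automorphisms of $\CC$ are again parameters \cite{Cl}, so the same formula holds at every embedding of $L$. Thus the Hodge numbers at each embedding depend only on $\xi$ and the signatures.

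Over a finite extension of $E$, the local system of the standard representation is $\Hom_F(H_1(A_0),H_1(A))$, for an abelian scheme $A$ over $X$ and a CM abelian variety $A_0$ \cite{RSZ}. Every $\xi$ occurs in tensor constructions on this representation. Hence $M(\pi)$, and any other Hecke multiplicity space in the cohomology of such a Shimura variety, is cut out by an algebraic correspondence from a Tate twist of a cohomology group of a smooth projective variety.

We next recall the theta correspondence. Let $V$ and $W$ be any hermitian spaces of even dimension. An additive character of $\A/F^+$ and a nonzero element of $F$ of trace zero determine a Weil representation $\omega_{V,W}$ of $\U(V)\times\U(W)$. We take both splitting characters to be trivial. For irreducible local representations, write $\pi\leftrightarrow\sigma$ if $\pi\otimes\sigma$ is a quotient of $\omega_{V,W}$.

We choose the element of trace zero so that the Fock model at each real place is
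$$\Sym(V^+{\otimes}W^+\oplus V^-{\otimes}W^-)\otimes\Sym\bigl((V^+{\otimes}W^-\oplus V^-{\otimes}W^+)^\vee\bigr).$$
If $W$ has signature $(r,s)$, the natural action of $K_V=\U(V^+)\times\U(V^-)$ here is twisted by $\det^{(r-s)/2}\otimes\det^{(s-r)/2}$, and symmetrically for $K_W$. Let $\CP_{V,W}$ be the first tensor factor, with this twisted action. It consists of joint harmonics. By the Cauchy formula, its isotypic components for $K_V$, or for $K_W$, are irreducible under $K_V\times K_W$.

\begin{theorem}\label{thm:local}
The local correspondence has the following properties.
\begin{enumerate}
\item Each of $\pi$ and $\sigma$ determines the other, and the map $\omega_{V,W}\to\pi\otimes\sigma$ is unique up to scalars {\rm\cite{Ho,Mi,GT}}.
\item Let $m=\dim W-\dim V\ge0$. For unramified data, unramified representations correspond only to unramified ones, and the parameter of $\sigma$ is that of $\pi$ together with $|\cdot|^{(m-1)/2},\dots,|\cdot|^{(1-m)/2}$. The analogous rule holds for infinitesimal characters {\rm\cite{Pr}}. At a split place, a tempered $\pi$ corresponds to the induced representation $\pi\times1_{\GL_m}$ {\rm\cite{Mi}}.
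\item At a nonsplit finite place, the dimensions in which $\pi$ first occurs in the two even Witt towers add up to $2\dim V+2$ {\rm\cite{SZ}}.
\item At a nonsplit finite place, let $\dim V=\dim W$ and let $\pi$ lie in the packet of $\Pi_v$. Then $\pi$ occurs if and only if $\eps(V)\eps(W)=\eps(\Pi_v)$, and in that case $\sigma$ lies in the packet of $\Pi_v$ {\rm\cite[\S4]{GI}}.
\item At a real place, if $V=W$ and $\pi$ is a discrete series with positive exponents, then $\pi\leftrightarrow\pi$ {\rm\cite{Li,Pa}}.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:fock}
At a real place, suppose $\pi\leftrightarrow\sigma$, and let $\mu$ be a $K_V$-type of $\pi$ that occurs in $\CP_{V,W}$. Then $\omega_{V,W}\to\pi\otimes\sigma$ is injective on the $\mu$-isotypic part of $\CP_{V,W}$.
\end{lemma}
\begin{proof}
The center of $\U(V)$ acts on polynomials of bidegree $(i,j)$ through a character that determines $i-j$. This difference is therefore the same for all $K_V$-types of $\pi$. Since $\mu$ occurs with $j=0$, it has minimal degree among them. By \cite[Lemma 4.1]{Ho} the map is nonzero on the joint harmonics of type $\mu$, and these are irreducible under $K_V\times K_W$.
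\end{proof}

The global lift of a cuspidal representation $\pi$ of $\U(V)$ is spanned by the functions $h\mapsto\int_{[\U(V)]}\theta_\phi(g,h)\overline{f(g)}\,dg$, for $f\in\pi$. It is cuspidal at its first occurrence in a Witt tower, and is then irreducible.

\begin{theorem}\label{thm:global}
Let $\pi$ be a cuspidal representation of $\U(V)$, with $\dim V=m$.
\begin{enumerate}
\item Let $\pi$ be tempered and $\dim W=m$. The lift to $\U(W)$ is nonzero if and only if all the local lifts are nonzero and $L(\frac12,\pi)\ne0$.
\item Let $\pi$ be tempered, $V$ and $W$ totally definite, and $\dim W=m+2$. The lift is nonzero if all the local lifts are.
\item If $m'<m$ is even and a partial standard $L$-function of $\pi$ has a pole at $(m-m'+1)/2$, then $\pi$ has a nonzero lift to some space of dimension $m'$.
\end{enumerate}
\end{theorem}

For (1) see \cite{Ya}, and for (3) see \cite{Ya} and \cite[Appendix B]{Liu}. Part (2) follows from the Rallis inner product formula \cite[Theorem 1.2 and \S11]{GQT}. The $L$-value there is $L(\frac32,\pi)\ne0$, and the archimedean zeta integrals are matrix coefficients of projections onto isotypic subspaces for a compact group.

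\section{A theta lift on the doubled Shimura variety}\label{sec:double}

Let $V$ and $V'$ have dimension $n$ and the same signatures, subject to the assumptions of section~\ref{sec:basic}. Let $G,G'$ be their unitary groups and $X,X'$ their Shimura varieties. Let $\pi$ and $\pi'$ be automorphic representations of $G$ and $G'$ whose base change is the same parameter $\Pi$. Fix an integer $a$, sufficiently large in terms of $n$ and $\lambda$.

\begin{definition}\label{def:link}
A \emph{link} between $\pi$ and $\pi'$ consists of a hermitian space $W$ with the same signatures as $V$, and characters $\alpha,\alpha'$ of $[\U(1)]$, both equal to $u\mapsto u^a$ at every real place, such that:
\begin{enumerate}
\item for each finite $v$ there is a representation $\sigma_v$ of $\U(W_v)$ with
$$\pi_v\alpha_v\leftrightarrow\sigma_v,\qquad \pi_v'^\vee\alpha'_v\leftrightarrow\sigma_v^\vee\alpha_v\alpha'_v;$$
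\item $L(\frac12,\Pi\alpha)$ and $L(\frac12,\Pi^\vee\alpha')$ are nonzero.
\end{enumerate}
\end{definition}

In this section and the next we suppose that a link is given. Put $\gamma=\alpha\alpha'$, and let $\Theta$ be the lift of the character $\gamma\circ\det$ from $\U(W)$ to $\U(V\oplus V')$. All of these groups are anisotropic. We identify $V_\tau$, $V'_\tau$ and $W_\tau$ for each $\tau$.

For members $I,I'$ of the discrete series packet, restriction to $G\times G'$ followed by orthogonal projection gives a map
$$\ell_{I,I'}:\Theta\longrightarrow\pi_I\alpha\otimes\pi_{I'}'^\vee\alpha'.$$
On the other hand, Theorem~\ref{thm:local}(5) gives a local map
$$\ell_\tau:\omega_{V,W}\otimes\omega_{V',W}\to(I_\tau\alpha\otimes I_\tau\alpha)\otimes(I_\tau^\vee\alpha\otimes I_\tau^\vee\alpha)\to I_\tau\alpha\otimes I_\tau^\vee\alpha,$$
in which the second arrow contracts the two representations of $\U(W_\tau)$.

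\begin{lemma}\label{lem:seesaw}
If $I\ne I'$ then $\ell_{I,I'}=0$. The pullback of $\ell_{I,I}$ to $\omega_{V\oplus V',W}$ is the product of the maps $\ell_\tau$ with a nonzero map on the finite part. In particular $\Theta\ne0$.
\end{lemma}
\begin{proof}
The theta kernel of $V\oplus V'$ restricts to the product of the kernels of $V$ and $V'$. Hence the inner product of the element of $\Theta$ attached to $\phi\otimes\phi'$ with a function $f\otimes f'$ on $[G\times G']$ is
$$\int_{[\U(W)]}\theta_\phi(f)(h)\,\theta_{\phi'}(f')(h)\,\gamma(\det h)^{-1}\,dh.$$
By Theorem~\ref{thm:global}(1), the lifts of $\pi_I\alpha$ and $\pi_{I'}'^\vee\alpha'$ are nonzero. They are isomorphic to $I\alpha\otimes\sigma_f$ and $(I'\alpha\otimes\sigma_f)^\vee\gamma$. The integral therefore vanishes unless $I=I'$. If $I=I'$, multiplicity one on $\U(W)$ shows that the second lift is $\gamma$ times the complex conjugate of the first, so the integral is a nonzero multiple of the canonical pairing. The factorization follows from Theorem~\ref{thm:local}(1).
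\end{proof}

Put $b=a-n/2$, and let $\CF$ be the self-dual representation of $\prod_\tau\GL_{2n}$ with highest weight $(b^n,(-b)^n)$ at each $\tau$. (In weights, a superscript indicates repetition.) By Theorem~\ref{thm:local}(2), $\Theta\alpha^{-1}$ has the infinitesimal character of $\CF$. Let $Y$ be the Shimura variety of $V\oplus V'$, and put
$$N=\Hom\bigl((\Theta\alpha^{-1})_f,H^{2d}(Y,\CF)\bigr).$$

\begin{proposition}\label{prop:rankone}
The space $N$ has dimension one. It is the tensor product of the lines $H^{2r_\tau s_\tau}(\fg_\tau,K_\tau;\Theta_\tau\alpha^{-1}\otimes\CF_\tau)$.
\end{proposition}
\begin{proof}
Let $\Theta'$ be any irreducible space of automorphic forms on $\U(V\oplus V')$ with $\Theta'_f\cong\Theta_f$. Its partial $L$-function is
$$\prod_{j=(1-n)/2}^{(n-1)/2}\zeta_F^T(s+j)\,L^T(s+j,\gamma),$$
which has a pole at $(n+1)/2$. So $\Theta'$ has a nonzero lift to a space $W'$ of dimension $n$. Its Satake parameters exclude a lift to dimension $n-2$, so this lift is cuspidal and irreducible. At every split place the lift is $\gamma_v\circ\det$, by Theorem~\ref{thm:local}(1). By strong approximation it is a character, and so it is $\gamma\circ\det$. At a nonsplit finite place, $\Theta_v$ cannot occur in dimension $n$ in both towers, by Theorem~\ref{thm:local}(3). Thus $W'_v\cong W_v$ for all finite $v$.

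Let $W_\tau$ and $W'_\tau$ have signatures $(r,s)$ and $(r',s')=(r+t,s-t)$. The only $K_{W'}$-type of $\gamma_\tau\circ\det$ occurs in the joint harmonics \cite{Ho}. After the twist is removed its weights are the positive integers $2a\mp(r-s)$, so it occurs in $\CP_{V\oplus V',W'}$. It follows that $r'\le2r$ and $s'\le2s$. By Lemma~\ref{lem:fock}, $\Theta'_\tau$ contains the $K$-type whose highest weights for $\U(2r)$ and $\U(2s)$ are
$$\bigl((2a-r+s)^{r'},0^{2r-r'}\bigr)+\tfrac{r'-s'}2,\qquad\bigl((2a+r-s)^{s'},0^{2s-s'}\bigr)+\tfrac{s'-r'}2.$$
This weight is $\lambda_0+2\rho(\fu\cap\fp)$. Here $\fu$ is the nilradical of a $\theta$-stable parabolic $\fq$ with Levi factor $\U(r',s')\times\U(2r-r',2s-s')$, and $\lambda_0=\det^{a+b}\otimes\det^{a-b}$. Moreover $\Theta'_\tau$ is unitary, with infinitesimal character $\lambda_0+\rho$. By \cite[Proposition 6.1 and Theorem 5.5]{VZ} it is $A_\fq(\lambda_0)$. The cohomology of $\Theta'_\tau\alpha^{-1}\otimes\CF_\tau$ therefore begins with a line in degree
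$$\dim(\fu\cap\fp)=r'(2s-s')+s'(2r-r')=2rs+2t^2.$$

Consequently $\Theta'$ contributes in degree $2d$ exactly when $t=0$ at every $\tau$, and it then contributes a line. This is the case for $\Theta$ itself. For any $\Theta'$ that contributes we have $W'\cong W$, and the nonvanishing of its lift says that $\Theta'$ is not orthogonal to $\Theta$. So the orthogonal complement of $\Theta$ contributes nothing.
\end{proof}

\section{Cohomology}\label{sec:cohomology}

The restriction of $\CF_\tau$ to $\GL_n\times\GL_n$ is the sum of the representations $\xi_0\otimes\xi_0^\vee$, where $\xi_0$ runs over the representations whose highest weight has entries in $[-b,b]$. As $a$ is large, the map $X\times X'\to Y$ induces
$$H^{2d}(Y,\CF)\longrightarrow H^{2d}(X\times X',\xi^\vee\otimes\xi).$$
The character $\beta=\alpha'/\alpha$ has finite order. Choose $L$-rational vectors $\phi$ in $(\Theta\alpha^{-1})_f$, $f$ in the contragredient of $\pi_f$, and $f'$ in the contragredient of $(\pi'^\vee\beta)_f$. Evaluate an element of $N$ at $\phi$, restrict it, project to the part where $(G\times G')(\A_f)$ acts by $\pi_f\otimes(\pi'^\vee\beta)_f$, and contract with $f\otimes f'$. This defines a morphism
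$$t_{\phi,f,f'}:N\longrightarrow M(\pi)\otimes_LM(\pi'^\vee\beta).$$

\begin{proposition}\label{prop:nondeg}
For suitable $\phi,f,f'$, the image of $t_{\phi,f,f'}$ is spanned by a nondegenerate tensor.
\end{proposition}
\begin{proof}
Write the tensor as a matrix using (\ref{eq:matsushima}). By Lemma~\ref{lem:seesaw} the matrix is diagonal. Each diagonal entry is a trilinear form in $(\phi,f,f')$. It suffices to show that none of these forms is zero, for then their product is nonzero at some $L$-rational point.

For a unitary representation with the appropriate infinitesimal character, the differentials in the $(\fg,K)$-complex vanish. By Lemma~\ref{lem:seesaw} and Proposition~\ref{prop:rankone}, we are therefore reduced to a statement at one real place $\tau$, which we drop from the notation. Let $\fp$, $\fp_V$, $\fp_{V'}$ be the noncompact parts of the complexified Lie algebras. We must find a cochain
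$$C\in\Hom_K\bigl(\textstyle\bigwedge^{2rs}\fp\otimes\CF,\ \Theta\alpha^{-1}\bigr)$$
and vectors $x\in\bigwedge^{rs}\fp_V\otimes\bigwedge^{rs}\fp_{V'}$ and $y\in\xi\otimes\xi^\vee\subset\CF$ such that $\ell_\tau(C(x\otimes y))\ne0$.

Let $T(i,j)$ be the representation of $K=\U(2r)\times\U(2s)$ with highest weight $(i^r,(-i)^r;\,j^s,(-j)^s)$. Write $\fg=\mathfrak{gl}(V)\otimes\mathfrak{gl}_2$, so that the Lie algebra $\mathfrak h$ of $G\times G'$ corresponds to the diagonal matrices in $\mathfrak{gl}_2$. Let $\mathfrak b\subset\mathfrak{gl}_2$ be the Borel subalgebra containing the nilpotent matrix
$$n_0=\begin{pmatrix}1&-1\\1&-1\end{pmatrix},$$
and put $\fq=\mathfrak{gl}(V)\otimes\mathfrak b$. Then $\fu\cap\fp=\fp_V\otimes n_0$. A generator $x_0$ of its top exterior power generates a copy of $T(s,r)$ in $\bigwedge^{2rs}\fp$. A generator $y_0$ of the $\fq$-stable line in $\CF$ generates a copy of $T(b,b)$. The $K$-type of $\Theta\alpha^{-1}$ found in Proposition~\ref{prop:rankone} is $T(b+s,b+r)$. We define $C$ to be the orthogonal projection to $T(s,r)\otimes T(b,b)$, followed by the Cartan product
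$$T(s,r)\otimes T(b,b)\longrightarrow T(b+s,b+r).$$
This product is multiplication of sections of line bundles on a flag variety, so it has no zero divisors.

The lowest $K_V$-type $\mu$ of $I$ is the Cartan product of a type $\mu_1$ in $\bigwedge^{rs}\fp_V$ and a type $\mu_2$ in $\xi$. For the positive system attached to $I$, their highest weights are the sum of the noncompact positive roots and the highest weight of $\xi$.

The projection of $\fu\cap\fp$ to $\fp_V\oplus\fp_{V'}$ is the antidiagonal. Hence the component of $x_0$ in $\bigwedge^{rs}\fp_V\otimes\bigwedge^{rs}\fp_{V'}$ is a nonzero multiple of the tensor dual to the wedge pairing. This tensor is nondegenerate and invariant under the diagonal $K_V$, so it has a nonzero component of type $\mu_1\otimes\mu_1^\vee$. There is thus a highest weight vector $x$ of this type, for $K_V\times K_{V'}$, with nonzero projection to $T(s,r)$.

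Since $\mathfrak h+\fq=\fg$, the vector $y_0$ generates $\CF$ under $\mathfrak h$. Its component in $\xi\otimes\xi^\vee$ is therefore nonzero. It is invariant under the diagonal $\GL(V)$, so it is a multiple of the identity tensor. As before we obtain a highest weight vector $y$ of type $\mu_2\otimes\mu_2^\vee$ with nonzero projection to $T(b,b)$. Then $C(x\otimes y)$ is a nonzero vector of type $\mu\otimes\mu^\vee$ in $T(b+s,b+r)$.

Finally, by Lemma~\ref{lem:fock}, $T(b+s,b+r)\alpha$ is the isomorphic image of the subspace of $\CP_{V,W}\otimes\CP_{V',W}$ on which $K_W$ acts by $\gamma$. The part of this subspace of type $\mu\alpha\otimes\mu^\vee\alpha$ lies in
$$(\mu\alpha\otimes\mu\alpha)\otimes(\mu^\vee\alpha\otimes\mu^\vee\alpha),$$
and is obtained by placing the identity tensor in the two $K_W$-factors. The first arrow in the definition of $\ell_\tau$ is injective here, again by Lemma~\ref{lem:fock}. Since $\mu$ has multiplicity one in $I$, the second arrow sends the identity tensor to a nonzero multiple of its trace. So $\ell_\tau(C(x\otimes y))\ne0$.
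\end{proof}

\begin{theorem}\label{thm:link}
If $\pi$ and $\pi'$ admit a link, there is an $L$-linear isomorphism of rational Hodge structures $M(\pi)\cong M(\pi')$, and a finite extension $E_1$ of $E$, such that the induced map on $\ell$-adic cohomology commutes with $\Gal(\overline\QQ/E_1)$ for all $\ell$.
\end{theorem}
\begin{proof}
Let $M(\beta)$ be the line in $H^0(X',L)$ belonging to $\beta$. Cup product identifies $M(\pi'^\vee\beta)$ with $M(\pi'^\vee)\otimes M(\beta)$, and Poincar\'e duality identifies the dual of $M(\pi'^\vee)$ with $M(\pi')(d)$. So Proposition~\ref{prop:nondeg} gives an isomorphism
$$M(\pi')\otimes_LN'\cong M(\pi),\qquad N'=N(d)\otimes_L M(\beta)^\vee.$$
At each embedding of $L$, the spaces $M(\pi)$ and $M(\pi')$ have the same Hodge numbers. As $N'$ has rank one over $L$, it is purely of type $(0,0)$.

Over a finite extension of $E$, the object $N'$ is cut out by an algebraic correspondence. By the de Rham comparison theorem, its Galois characters at the finite places of $L$ are Hodge-Tate with all weights zero, and so have finite order. By \cite[Theorem 2]{KM}, their values on Frobenius elements lie in $L$ and do not depend on the place of $L$. Hence they all become trivial over the same finite extension $E_1$. A basis of $N'$ now gives the isomorphism.
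\end{proof}

It remains to construct links. The next two sections provide the nonvanishing that this requires.

\section{Congruences and central values}\label{sec:congruences}

In this section and the next, $\Pi$ is a parameter that is square integrable at a nonsplit finite place $v_0$. We assume that the integers
$$h_{\tau,i}=\lambda_{\tau,i}+\tfrac n2+1-i$$
are all at least $3$.

Fix a prime $p$ and an isomorphism $\overline\QQ_p\cong\CC$. Let $\chi$ be the cyclotomic character, of Hodge-Tate weight $1$. There is a representation $R$ of $G_F$ that corresponds to $\Pi|\cdot|^{1/2}$ at every finite place (\cite[Theorem 2.1.1]{BLGGT}, \cite{Ca}). It is pure of weight $-1$, and satisfies $R^c\cong R^\vee(1)$ with a totally odd polarization. We regard $R$ as a lattice over the ring of integers $\OO$ of a large finite extension of $\QQ_p$, with uniformizer $\varpi$, and put $\Rb=R/\varpi$.

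\begin{definition}
The prime $p$ is \emph{good} for $\Pi$ if it splits completely in $F$, $\Pi$ is unramified above it, $p>1+4n+4\sum_ih_{\tau,i}$ for all $\tau$, and $\Rb$ is absolutely irreducible on $G_{F(\zeta_p)}$.
\end{definition}

There are infinitely many good primes. Indeed, $R[1/p]$ is irreducible because of the place $v_0$ \cite{TY}. So the last condition holds for a set of primes of density one \cite[Proposition 5.3.2]{BLGGT}.

Let $p$ be good. Each $\tau$ determines two conjugate places of $F$ above $p$. The Hodge-Tate weights of $R$ are the $h_{\tau,i}$ at one of them and the $1-h_{\tau,i}$ at the other. Let $\Sigma$ be the set of places of the second kind. We will use the following consequence of Fontaine-Laffaille theory \cite{FL}:
\begin{itemize}
\item[(FL)] the reduction of a crystalline representation of $G_{\QQ_p}$ with weights in $[3,p-2]$ has no constituent equal to $1$, $\bar\chi$ or $\bar\chi^2$.
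\end{itemize}

\begin{theorem}\label{thm:converse}
Let $p$ be good. Suppose that for $i=0,1$, and every large finite set of places $T$, the map
$$H^1(G_{F,T},R(-i))\longrightarrow\prod_{w\in\Sigma}H^1(F_w,R(-i))$$
is injective. Then $L(\frac12,\Pi)\ne0$.
\end{theorem}

The proof takes up the rest of the section. Let $W_0$ be a totally positive definite space of dimension $n$ with $\eps(W_{0,v})=1$ for all finite $v\ne v_0$. By Theorem~\ref{thm:class}, $\Pi$ is the base change of a representation $\pi_0$ of $\U(W_0)$.

At each finite place $\pi_0$ has a nonzero lift to some space of dimension $n+2$. At an inert place where everything is unramified, it has a nonzero lift to both such spaces, by parts (2)--(4) of Theorem~\ref{thm:local}. At a real place it occurs in the Fock model for the positive definite space, since $\lambda_{\tau,n}\ge n/2+1$. Theorem~\ref{thm:global}(2) therefore gives a totally positive definite space $\CV$ of dimension $n+2$ such that the lift $J$ of $\pi_0$ to $\CG=\U(\CV)$ is nonzero. The highest weight of $J_\tau$ is
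\begin{equation}\label{eq:weight}
(\lambda_{\tau,1}-1,\dots,\lambda_{\tau,n}-1,\tfrac n2,\tfrac n2),
\end{equation}
and its base change is $\Pi\boxplus|\cdot|^{1/2}\boxplus|\cdot|^{-1/2}$. Fix an orthogonal basis of $\CV$, and let $\CH\subset\CG$ be the stabilizer of the last basis vector $e$.

\begin{definition}
An irreducible space $\Psi$ of automorphic forms on $\CG$ \emph{meets} $J$ if $\int_{[\CH]}f'\bar f\ne0$ for some $f\in\Psi$ and $f'\in J$.
\end{definition}

\begin{lemma}\label{lem:meets}
If $\Psi$ is tempered and meets $J$, then $L(\frac12,\Psi)\ne0$.
\end{lemma}
\begin{proof}
Since $J$ is a lift from $\U(W_0)$, there are $\phi\in\omega_{\CV,W_0}$ and $f\in\Psi$ such that the function
$$\Phi(g)=\int_{[\CH]}\theta_\phi(hg,1)\overline{f(hg)}\,dh$$
is nonzero at $g=1$. Let $W_1$ be the sum of $W_0$ and a hyperbolic plane, and use the mixed model $\omega_{\CV,W_1}=\mathcal S(\CV(\A))\otimes\omega_{\CV,W_0}$. The unipotent radical of a proper parabolic subgroup of $\U(W_1)$ has a one-dimensional center. Consider the Fourier coefficient of index $(e,e)$ of $\theta_{\phi_1\otimes\phi}(f)$ along this center. By Witt's theorem it unfolds to
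$$\int_{\CH(\A)\backslash\CG(\A)}\phi_1(g^{-1}e)\,\Phi(g)\,dg,$$
which is nonzero for suitable $\phi_1$. So $\Psi$ has a nonzero lift to $\U(W_1)$, and Theorem~\ref{thm:global}(1) applies.
\end{proof}

Every automorphic representation $\Psi$ of $\CG$ has an isobaric base change, compatible at split and at unramified places \cite[Corollaire 5.3]{La}. It therefore has a semisimple Galois representation $R_\Psi$, which we normalize in the same way as $R$. Thus $R_J$ is the sum of $R[1/p]$, $1$ and $\chi$. We now approximate $J$ by representations that meet it.

Using the places in $\Sigma^c$ and our basis, identify $\CG(F^+\otimes\QQ_p)$ with $\prod_\tau\GL_{n+2}(\QQ_p)$. Let $K_p$ be the product of the parahoric subgroups that are block upper triangular of type $(n,1,1)$ modulo $p$. Let $K=K^pK_p$ with $K^p$ sufficiently small. For a $K_p$-module $\Lambda$, let $S(\Lambda)$ be the space of functions $f:\CG(F^+)\backslash\CG(\A_f)\to\Lambda$ with $f(g\kappa)=\kappa_p^{-1}f(g)$ for $\kappa\in K$. This functor is exact.

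Let $\Lambda_0$ be the Weyl lattice in the dual of the representation of highest weight (\ref{eq:weight}). Let $t_\tau$ be the matrix $\mathrm{diag}(p,\dots,p,1,1)$ in the factor $\tau$, and put $m_\tau=\sum_i(\lambda_{\tau,i}-1)$. Then $p^{m_\tau}t_\tau$ preserves $\Lambda_0$. So the operator
$$U_\tau f(g)=p^{m_\tau}\sum_u ut_\tau\cdot f(gut_\tau)$$
acts on $S(\Lambda_0)$. Here $u$ runs over representatives modulo $p$ of the integral upper unipotent matrices of type $(n,2)$.

By Casselman's theory, the eigenvalues of $U_\tau$ on the $K_p$-invariants of a local representation are the numbers
\begin{equation}\label{eq:eigenvalue}
p^{\sum_i\lambda_{\tau,i}}\,\omega_{\pi_1}(p).
\end{equation}
In this formula $\pi_1\otimes\pi_2$ runs over the constituents of the normalized Jacquet module of type $(n,2)$ with $\pi_1$ unramified and $\pi_2$ Iwahori-spherical, and $\omega_{\pi_1}$ is the central character. For $J$ we may take $\pi_1$ to be the local component of $\pi_0$, by Theorem~\ref{thm:local}(2). Then (\ref{eq:eigenvalue}) is a value of the $p$-adic avatar of the central character of $\pi_0$, and so is a unit.

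Thus $J$ contributes an eigenvector $j\in S(\Lambda_0)$ on which every $U_\tau$ acts by a unit. By weak approximation at $p$, after translating $j$ away from $p$ we may assume $j(1)\ne0$. Fix a large set $T$, containing the places above $p$, outside which $K$ is hyperspecial. Let $\mm$ be the maximal ideal attached to $j$ in the algebra generated by the $U_\tau$ and the Hecke operators at split places outside $T$.

For $m\ge1$ put $k=(p-1)p^m$. Let $D_k\subset\Sym^k\OO^{n+2}$ be the span of the powers $y^k$, where $y\in\ZZ_p^{n+2}$ has a unit as its last coordinate. This set of vectors $y$ is stable under the parahoric and under the matrices $ut_\tau$. Put $\Lambda_k=\Lambda_0\otimes\bigotimes_\tau D_k$. The same formula defines $U_\tau$ on $S(\Lambda_k)$.

The linear form $y^k\mapsto y_{n+2}^k$ induces a surjection $\mathrm{pr}:\Lambda_k\to\Lambda_0$, which commutes with $\CH$ after $p$ is inverted. Since $y_{n+2}^k\equiv1\pmod{p^m}$, it commutes modulo $p^m$ with $K_p$ and with the operators $p^{m_\tau}ut_\tau$. We obtain a Hecke equivariant surjection
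$$S(\Lambda_k)_\mm\longrightarrow S(\Lambda_0)_\mm/p^m.$$
Let $\CZ$ be the set of $\Psi$ that contribute to $S(\Lambda_k)_\mm$ for some $m\ge1$ and that meet $J$.

\begin{lemma}\label{lem:ordinary}
Let $\Psi\in\CZ$ and $w\in\Sigma^c$. Then $R_\Psi|_{G_{F_w}}$ has a crystalline subrepresentation of dimension $n$ with weights $h_{\tau,i}$. The quotient has weights $1$ and $-k$, and its reduction has constituents $1$ and $\bar\chi$.
\end{lemma}
\begin{proof}
Decompose $\Lambda_k[1/p]$ by Pieri's rule. On a summand in which one of the $n$ smallest entries of the highest weight at $\tau$ has increased, the eigenvalues of $U_\tau$ are divisible by $p$. So only the Cartan product survives localization at $\mm$. Thus $\Psi_\tau$ has the weight (\ref{eq:weight}) with its last entry lowered by $k$. The representation $R_\Psi$ is semistable at $w$, with Hodge slopes
$$-h_{\tau,1}<\dots<-h_{\tau,n}<-1<k.$$

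Choose $\pi_1\otimes\pi_2$ so that (\ref{eq:eigenvalue}) is a unit. The $n$ Frobenius eigenvalues belonging to $\pi_1$ have product $p^{-n/2}\omega_{\pi_1}(p)$, of valuation $-\sum_ih_{\tau,i}$. Hence the Newton polygon touches the Hodge polygon at $n$. These $n$ slopes are at most $-3$, the other two are at least $-1$, and the former define a weakly admissible submodule. Because of the gap in slopes, $\pi_1$ and $\pi_2$ are unlinked and $\Psi_w=\pi_1\times\pi_2$. As $\pi_1$ is unramified, the monodromy vanishes on the submodule.

The reduction of $R_\Psi$ is $\Rb\oplus1\oplus\bar\chi$. By (FL), the two characters occur in the quotient.
\end{proof}

Let $A_0$ be the universal deformation ring of the pseudocharacter $\tr\Rb+1+\bar\chi$ of $G_{F,T}$. It is noetherian, and topologically generated by traces of Frobenius at split places \cite{Ch}. It acts on each $S(\Lambda_k)_\mm$ through the Hecke algebra. Every $\Psi\in\CZ$ defines a point of $\spec A_0$, and $J$ defines a map $\vartheta:A_0\to\OO$, whose kernel we call $\fP$.

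\begin{lemma}\label{lem:closure}
The point $\fP$ lies in the Zariski closure of $\CZ$.
\end{lemma}
\begin{proof}
Let $j^*\in S(\Lambda_0^\vee)$ be a nonzero multiple of the form corresponding to the complex conjugate of $j$. For $f\in S(\Lambda_0)$ put
$$P(f)=\sum_{h\in\CH(F^+)\backslash\CH(\A_f)/K\cap\CH(\A_f)}\langle f(h),j^*(h)\rangle.$$
Then $P(j)\ne0$, since it is a nonzero multiple of $\sum\|j(h)\|^2$.

Choose $j_m\in S(\Lambda_k)_\mm$ lifting $j$. For $x\in A_0$ we have
$$P(\mathrm{pr}(xj_m))\equiv\vartheta(x)P(j)\pmod{p^m}.$$
Since $\mathrm{pr}$ commutes with $\CH$, the functional $P\circ\mathrm{pr}$ is a finite sum of integrals over $[\CH]$ against conjugates of elements of $J$. It therefore vanishes on every representation that does not meet $J$. So if $x$ vanishes on $\CZ$, the left side is zero for all $m$, and $\vartheta(x)=0$.
\end{proof}

\begin{lemma}\label{lem:split}
Under the hypothesis of Theorem~\ref{thm:converse}, there is a $\Psi\in\CZ$ such that $R_\Psi$ contains $R[1/p]$.
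\end{lemma}
\begin{proof}
Let $\spec A$ be a reduced irreducible component of the closure of $\CZ$ that contains $\fP$. The points of $\CZ$ on it are dense in it. Let $t$ be the pseudocharacter over $A$.

The residual constituents $\Rb$, $1$, $\bar\chi$ are distinct; index them by $R$, $0$, $1$. By \cite[Theorem 1.4.4]{BC}, the algebra $\CA=A[G_{F,T}]/\ker t$ is a generalized matrix algebra, whose entries $\CA_{i,i'}$ are finitely generated torsion-free $A$-modules. For $\{i,i'\}=\{0,1\}$, there is an injection
\begin{equation}\label{eq:ext}
\Hom_A(\CA_{R,i}/\CA_{R,i'}\CA_{i',i},\ A/\fP)\longrightarrow H^1(G_{F,T},R(-i)),
\end{equation}
and the extensions of $\chi^i$ by $R$ in its image are $\CA$-modules \cite[Theorem 1.5.5 and Proposition 1.5.10]{BC}.

We claim that these extensions split at each $w\in\Sigma$. By (FL) and duality, neither $1$ nor $\bar\chi$ is a constituent of $\Rb|_{G_{F_w}}$. Choose $z\in\OO[G_{F_w}]$ that acts as $1$ on these two characters and as $0$ on the constituents of $\Rb|_{G_{F_w}}$. Let $e_w=\lim z^{m!}$, an idempotent of $\CA$. By the dual of Lemma~\ref{lem:ordinary}, $e_w$ projects each $R_\Psi$ onto a plane stable under $G_{F_w}$. By density,
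$$(1-e_w)\,g\,e_w=0\quad\text{in }\CA,\qquad g\in G_{F_w}.$$
In any of our extensions, the image of $e_w$ is therefore a $G_{F_w}$-stable complement to $R$. This proves the claim.

By hypothesis, the source of (\ref{eq:ext}) is zero. After localizing at $\fP$, Nakayama's lemma gives
$$\CA_{R,i}=\CA_{R,i'}\CA_{i',i}=\CA_{R,i}\CA_{i,i'}\CA_{i',i}.$$
The ideal $\CA_{i,i'}\CA_{i',i}$ lies in $\fP$, because $t\equiv\tr R+1+\chi$ modulo $\fP$. So $\CA_{R,i}$ vanishes at $\fP$, and being torsion-free it is zero. It follows that $t=t_1+t_2$, where $t_1$ has dimension $n$ and specializes to $\tr R$ at $\fP$.

At a point $\Psi\in\CZ$ of $\spec A$, the pseudocharacter $t_1$ is the trace of a summand of $R_\Psi$ lifting $\Rb$. This summand is polarized with the same multiplier and sign as $R$. By Lemma~\ref{lem:ordinary} it is crystalline with the same weights as $R$, which lie in the Fontaine-Laffaille range. So it is automorphic \cite[Theorem 4.2.1]{BLGGT}. Its conductor is bounded, since it is unramified outside $T$ and its Swan conductors away from $p$ are those of $\Rb$. There are only finitely many such representations.

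Hence each $t_1(g)$ takes finitely many values on a dense set, and is algebraic over $\OO$. Since $A$ is a domain, $\vartheta$ is injective on the subring of such elements. So $t_1=\tr R$ on all of $\spec A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Take $\Psi$ as in Lemma~\ref{lem:split}. Let $\Pi_1$ be the cuspidal constituent of its base change whose Galois representation contains $R[1/p]$. As $2n>n+2$, it is not part of a longer Speh block, and so it is unitary and tempered. Let $R'$ be the complement of $R[1/p]$ in its Galois representation. We show that $R'=0$. If not, let $\delta$ be the unitary Hecke character attached to $\det R'$.

If $\dim R'=1$, then $L^T(s,\Pi_1\otimes\delta^{-1})=L^T(s,\Pi\otimes\delta^{-1})\zeta_F^T(s)$. This has a pole at $1$, contradicting the cuspidality of $\Pi_1$. If $\dim R'=2$, comparison of Euler factors gives
$$L^T(s,\Pi_1,\textstyle\bigwedge^2\otimes\delta^{-1})\,L^T(s,\Pi,\Sym^2\otimes\delta^{-1})=L^T(s,\Pi_1\times\Pi\otimes\delta^{-1})\,\zeta_F^T(s).$$
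Rankin-Selberg $L$-functions, and twisted exterior and symmetric square $L$-functions, do not vanish at $1$ \cite{Sh}. So a factor on the left has a pole there, and so does its product with the complementary square. Hence $\Pi_1$ or $\Pi$ is isomorphic to its dual twisted by $\delta$. By Lemma~\ref{lem:ordinary}, its set of exponents at $\tau$ is then stable under $x\mapsto-k-x$. But it contains an exponent larger than $\frac12$, and none smaller than $-k-\frac12$. This is a contradiction.

Thus $\Pi_1=\Pi$, and the base change of $\Psi$ is $\Pi\boxplus\Pi_2$ with $\Pi_2$ on $\GL_2$. The exponents $\frac12$ and $-\frac12-k$ of $\Pi_2$ are not consecutive, so $\Pi_2$ is not one-dimensional. It follows that $\Psi$ is tempered. Lemma~\ref{lem:meets} gives $L(\frac12,\Pi)L(\frac12,\Pi_2)\ne0$.
\end{proof}

\section{Twisting Selmer groups}\label{sec:selmer}

We keep the assumptions on $\Pi$ made at the start of section~\ref{sec:congruences}.

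\begin{theorem}\label{thm:nonvanishing}
Suppose that $\eps(\Pi)=1$, and that:
\begin{enumerate}
\item[(a)] at each finite place $w$ of $F$, either $\Pi_w$ is unramified, or $\rec(\Pi_w)$ has no inertia invariants, or $w=w^c$ and $\Pi_w$ is an unramified twist of the Steinberg representation;
\item[(b)] at some place $w_1$, inertia acts on $\rec(\Pi_{w_1})$ by a scalar character of order greater than $n$.
\end{enumerate}
Then there is a character $\nu$ of $[\U(1)]$ of finite order, trivial at every nonsplit place, such that $L(\frac12,\Pi\nu)\ne0$.
\end{theorem}

Fix a large good prime $p$, prime to the order of the image of inertia in each $\rec(\Pi_w)$. Assume that $\OO$ contains a primitive $p$th root of unity $\zeta$. In the course of the proof we replace $\Pi$ by other parameters with the same weight and the same $\Rb$, unramified above $p$ and square integrable at $v_0$. They all satisfy (b), with the same character, and the following weakening of (a):
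\begin{enumerate}
\item[(a$'$)] no $\rec(\Pi_w)$ has as a summand an unramified twist of the two-dimensional special representation.
\end{enumerate}
We call such parameters \emph{admissible}. Condition (a) implies (a$'$) because $n\ge4$.

Let $\Pi$ be admissible and $i\in\{0,1\}$. By purity, (a$'$) and local duality, the groups $H^j(F_w,R(-i))$ are finite for all $w\nmid p$. Put $M=\Rb(-i)$ and $M^*=M^\vee(1)$. Define $\CL_w\subset H^1(F_w,M)$ to be zero for $w\in\Sigma$, everything for $w\in\Sigma^c$, and the image of $H^1(F_w,R(-i))$ for $w\nmid p$. The last is the unramified subspace if $R$ is unramified at $w$. Let $\Sel_i(\Pi)\subset H^1(F,M)$ be the Selmer group, and $\Sel_i^*(\Pi)\subset H^1(F,M^*)$ the dual Selmer group.

\begin{lemma}\label{lem:selbasic}
The groups $\Sel_i(\Pi)$ and $\Sel_i^*(\Pi)$ have the same dimension, and conjugation by $c$ identifies $\Sel_0^*(\Pi)$ with $\Sel_0(\Pi)$. If $\Sel_0(\Pi)=\Sel_1(\Pi)=0$, then $L(\frac12,\Pi)\ne0$.
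\end{lemma}
\begin{proof}
We use the Greenberg-Wiles formula. For $w\nmid p$, finiteness gives $\dim\CL_w=\dim H^0(F_w,M)$, so these places contribute nothing. By (FL), the places in $\Sigma$ contribute $0$ and those in $\Sigma^c$ contribute $n$. Each complex place contributes $-n$. The total is zero.

For $w\nmid p$, the images of the finite groups $H^1(F_w,R)$ and $H^1(F_w,R^\vee(1))$ are orthogonal and have complementary dimensions. This gives the second assertion.

For $w\in\Sigma$ the group $H^1(F_w,R(-i))$ is torsion-free, since $H^0(F_w,M)=0$. So the kernel of the map in Theorem~\ref{thm:converse} is saturated, and its reduction injects into $\Sel_i(\Pi)$. The last assertion follows from that theorem.
\end{proof}

\begin{lemma}\label{lem:relative}
The sign $(-1)^{\dim\Sel_0(\Pi)}\eps(\Pi)$ is the same for all admissible $\Pi$.
\end{lemma}
\begin{proof}
Since the polarization is totally odd, the induction of $R$ to $G_{F^+}$ has a perfect alternating pairing with values in $\OO(1)$. By Shapiro's lemma, $\Sel_0(\Pi)$ is the Selmer group of a self-dual Selmer structure $(\CL_v)$ on its reduction. Let $(\CL_v')$ come from a second admissible parameter $\Pi'$, and put $\delta_v=\dim\CL_v/(\CL_v\cap\CL'_v)$. The dimensions of the two Selmer groups differ modulo $2$ by $\sum\delta_v$ \cite[Theorem 1.4]{MR1}. For finite $v\nmid p$, the main theorem of \cite{Ne} states that $(-1)^{\delta_v}$ is the ratio of the local root numbers of the two symplectic representations. Above $p$ and $\infty$, both the local conditions and the root numbers agree.
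\end{proof}

Call a homomorphism $\nu:G_F\to\FF_p$ \emph{anticyclotomic} if $\nu^c=-\nu$. Then $\zeta^\nu$ comes from a character of $[\U(1)]$, and we write $\Pi\nu$ for the twist. If $\nu$ is trivial above $p$, at the places ramified in $F$ or for $\Pi$, and is ramified only at split places, then it is trivial at all nonsplit places. In that case $\Pi\nu$ is admissible and $\eps(\Pi\nu)=\eps(\Pi)$.

By (b) there is an element $z$ of the inertia group at $w_1$, of pro-order prime to $p$, that acts on $R$ by a scalar of order greater than $n$. Let $T$ be a finite set of places of $F^+$ containing those above $p$ and those ramified in $F$ or for $\Pi$.

\begin{lemma}\label{lem:character}
Let $v\notin T$ split as $ww^c$. Every homomorphism $G_{F_w}\to\FF_p$ is the restriction of an anticyclotomic $\nu$ with the following properties. It is trivial above $T$. Away from $v$, it ramifies only at split places where the local cohomology of $\Rb$ and $\Rb(-1)$ vanishes.
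\end{lemma}
\begin{proof}
Let $\eta$ be the quadratic character of $F/F^+$. The anticyclotomic homomorphisms form the group $H^1(F^+,\FF_p(\eta))$. By Poitou-Tate duality, it suffices to show that each nonzero class $y$ in the finite group $H^1(G_{F^+,T\cup\{v\}},\mu_p(\eta))$ is locally nontrivial at some new place of the permitted kind.

The restriction of $y$ to $G_{F(\zeta_p)}$ is a nonzero homomorphism, and $y(z)=0$. Choose $g$ in this group with $y(g)\ne0$. For some $j$, the matrix $\Rb(z^jg)$ does not have the eigenvalue $1$. Any place with Frobenius $z^jg$ in a large enough finite quotient will do.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $\Pi$ be admissible. There is an anticyclotomic $\nu$, trivial at all nonsplit places, such that $\Pi\nu$ is admissible, $\Sel_1(\Pi\nu)=0$, and $\dim\Sel_0(\Pi\nu)\le1$.
\end{proposition}
\begin{proof}
Suppose that $i=1$ and $\Sel_1(\Pi)\ne0$, or that $i=0$ and $\dim\Sel_0(\Pi)\ge2$. We find a twist that lowers the dimension of $\Sel_i$ and does not raise that of $\Sel_{1-i}$. The proposition follows by repeating this.

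Choose nonzero classes $x\in\Sel_i(\Pi)$ and $y\in\Sel_i^*(\Pi)$, with $x$ and $y^c$ independent if $i=0$. The classes $x,y,x^c,y^c$ have coefficients in
$$\Rb(-i),\qquad\Rb^c(i),\qquad\Rb^c(-i),\qquad\Rb(i).$$
Comparing determinants on inertia above $p$, we see that the only isomorphisms among these modules are the evident ones when $i=0$.

Let $F'$ be the extension of $F(\zeta_p)$ cut out by $R/p$. It is Galois over $F^+$. The element $z$ is central in $\Gal(F'/F)$ and acts by a nontrivial scalar on each of the four modules, so restriction to $G_{F'}$ is injective on their first cohomology groups. The modules are absolutely irreducible, so the image of the homomorphism $(x,y,x^c,y^c)$ on $G_{F'}$ spans their direct sum. As $p$ is odd, a nonzero quadratic form cannot vanish on a spanning subgroup. Hence there is a $g\in G_{F'}$ with
\begin{equation}\label{eq:pairing}
\langle x(g),y(g)\rangle-\langle x(cgc),y(cgc)\rangle\ne0.
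\end{equation}
By Chebotarev we may take $g$ to be a Frobenius element at a place $w$ of $F$, above a place $v\notin T$ that splits completely in $F'$. Let $g_0$ lift a generator of tame inertia at $w$.

For $s\in\FF_p^\times$, let $\nu$ be given by Lemma~\ref{lem:character}, with $\nu(g)=1$ and $\nu(g_0)=s$. Twisting by $\nu$ changes no local condition away from $v$. At $w$, the group $G_{F_w}$ acts trivially on $R(-i)/p$. The finite group $H^1(F_w,R(-i)\zeta^\nu)$ is the image of the invariants of $R(-i)\zeta^\nu\otimes\QQ_p/\ZZ_p$, and these are the elements $u/(\zeta-1)$ with $u\in R(-i)$. The corresponding cocycle reduces modulo $\varpi$ to $\nu\otimes u$. So the new local condition is $\nu\otimes M$, at $w$ and likewise at $w^c$.

Let $\mathcal S$ be the Selmer group of $M$ with no condition above $v$. Define $A,B:\mathcal S\to M\oplus M$ by
$$A(x')=(x'(g_0),x'(cg_0c)),\qquad B(x')=(x'(g),x'(cgc)).$$
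Then $\Sel_i(\Pi)=\ker A$ and $\Sel_i(\Pi\nu)=\ker(A-sB)$. By global reciprocity, the image of $A$ is annihilated by the functional
$$(u_1,u_2)\longmapsto\langle u_1,y(g)\rangle-\langle u_2,y(cgc)\rangle.$$
(The sign appears because $c$ inverts the tame character with values in $\mu_p$.) By (\ref{eq:pairing}), $B(x)$ is not in the image of $A$, while $x\in\ker A$. So the generic rank of $A-sB$ exceeds the rank of $A$. The minors of $A-sB$ have degree at most $2n$ in $s$, so the generic rank is attained with at most $2n$ exceptions.

The same description holds for $\Sel_{1-i}$, where the generic rank is at least the rank at $s=0$. Since $p-1>4n$, some $s\in\FF_p^\times$ is generic for both.
\end{proof}

\begin{corollary}\label{cor:even}
If $\Pi$ is admissible and $\dim\Sel_0(\Pi)$ is even, then $L(\frac12,\Pi\nu)\ne0$ for some $\nu$ as above. In particular $\eps(\Pi)=1$.
\end{corollary}
\begin{proof}
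The twist in Proposition~\ref{prop:lower} preserves the root number, and so preserves the parity of $\dim\Sel_0$ by Lemma~\ref{lem:relative}. Both Selmer groups of $\Pi\nu$ therefore vanish, and Lemma~\ref{lem:selbasic} applies.
\end{proof}

\begin{proposition}\label{prop:raise}
If $\Pi$ satisfies (a) and (b), there is an admissible $\Pi'$ with $\eps(\Pi')=-\eps(\Pi)$.
\end{proposition}
\begin{proof}
We use the theorem of Bellovin and Gee \cite[\S5]{BG}. Since $p$ is good, it provides an automorphic polarized lift of $\Rb$, with the same multiplier as $R$, that lies on prescribed components of the local polarized deformation rings at a finite set of places and is unramified elsewhere. The places need not split in $F$. The components above $p$ must be potentially diagonalizable.

At the places in $T$ we prescribe components containing $R$, crystalline above $p$. We add an inert place $q\notin T$ whose Frobenius is a complex conjugation in the field cut out by $\mu_p$ and the polarized representation $\Rb$. Then $Nq\equiv-1\pmod p$, and $\Rb$ is trivial on $G_{F_q}$. The polarization is symmetric, so an orthogonal basis splits $\Rb$ at $q$ into $n$ polarized characters. Lift each by the unramified character sending arithmetic Frobenius to $-Nq$. Then multiply one of them by a ramified character of order $p$ that is trivial on $F_q^{+\times}$. We prescribe a component containing this lift. No two Frobenius eigenvalues of the lift have ratio $Nq^2$. So the monodromy operator vanishes near it, and hence on the whole component.

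Let $\Pi'$ be the resulting parameter. It has conductor exponent $1$ at $q$, so $\eps(\Pi'_q)=-\eps(\Pi_q)$. It remains to compare $\Pi$ and $\Pi'$ at the places $w\nmid p$ above $T$. The two local representations are pure and lie on a common component. By \cite[Lemmas 1.3.2 and 1.3.4]{BLGGT} they are isomorphic on inertia, monodromy included. In particular $\Pi'$ is admissible.

If $\Pi_w$ is unramified or has no inertia invariants, the local conditions of $\Pi$ and $\Pi'$ agree: both are unramified, or both are zero. By \cite{Ne} the root numbers agree. If $\Pi_w$ is an unramified twist of the Steinberg representation, then so is $\Pi'_w$. The twisting characters are conjugate self-dual, so they take the values $\pm1$. As $p$ is large, the sign is determined by $\Rb$, and $\Pi_w\cong\Pi'_w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonvanishing}]
Let $\Pi'$ be as in Proposition~\ref{prop:raise}. Then $\eps(\Pi')=-1$, so $\dim\Sel_0(\Pi')$ is odd by Corollary~\ref{cor:even}. By Lemma~\ref{lem:relative}, $\dim\Sel_0(\Pi)$ is even. Now apply Corollary~\ref{cor:even} to $\Pi$.
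\end{proof}

\section{Jacquet-Langlands correspondences}\label{sec:JL}

Let $V$ and $V'$ be non-isomorphic hermitian spaces of even dimension $n\ge4$ with the same signatures, positive definite at some real place and indefinite at another. Let $S$ be the set of places where they differ. It is a nonempty set of nonsplit finite places, of even cardinality. Let $\pi$ be an automorphic representation of $G=\U(V)$ whose base change is a parameter $\Pi$, of any weight. We consider the following condition.
\begin{itemize}
\item[($*$)] For $v\in S$, the representation $\Pi_v$ is square integrable, and $\eps(\Pi_v\alpha_v)$ takes both signs as $\alpha_v$ runs over the characters of $\U(1)(F_v^+)$.
\end{itemize}
This holds at $v$ if $\pi_v$ is a twist of the Steinberg representation. Indeed, the Steinberg representation of $\GL_n(F_v)$ has root number $-1$, and its ramified twists have root number $1$. (For a cohomological $\pi$ with such a component, the base change is automatically cuspidal.) The condition also holds if $v$ ramifies in $F$ and $\Pi_v$ is square integrable with odd conductor exponent, since the unramified quadratic twist then changes the sign.

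A \emph{transfer} of $\pi$ is an automorphic representation $\pi'$ of $G'=\U(V')$ with base change $\Pi$, such that for each finite $v\notin S$ some similitude $V_v\to V'_v$ carries $\pi_v$ to $\pi'_v$. Under ($*$), transfers exist by Theorem~\ref{thm:class}.

\begin{lemma}\label{lem:similitude}
Under $(*)$, the object $M(\pi')$ does not depend on the transfer $\pi'$.
\end{lemma}
\begin{proof}
A local similitude whose multiplier is a norm acts by an inner automorphism. So two transfers differ at a finite set $D$ of nonsplit finite places, by similitudes whose multipliers are not norms. At a place of $S$ the packet has one member, which every similitude fixes. Adding such a place if necessary, we may assume that $D$ has even cardinality.

Choose a totally positive $x\in F^+$ that fails to be a local norm exactly on $D$. Since $n$ is even, $V'$ has a rational similitude with multiplier $x$. It induces an automorphism of the Shimura datum that exchanges the finite parts of the two transfers.
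\end{proof}

\begin{theorem}\label{thm:JL}
Suppose that $\pi$ satisfies $(*)$; for instance, that $\pi_v$ is a twist of the Steinberg representation for all $v\in S$. Let $\pi'$ be a transfer of $\pi$. For a sufficiently large coefficient field $L$, there is an $L$-linear isomorphism of rational Hodge structures
$$M(\pi)\cong M(\pi').$$
There is a finite extension $E_1$ of the reflex field such that the induced isomorphism $M(\pi)\otimes\QQ_\ell\cong M(\pi')\otimes\QQ_\ell$ commutes with $\Gal(\overline\QQ/E_1)$ for every prime $\ell$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:link} and Lemma~\ref{lem:similitude}, it is enough to link $\pi$ to one transfer. For finite $v\notin S$, the space $V'_v$ is isometric to $-V_v$, because $n$ is even. We use such isometries to define $\pi'$.

Let $T$ be the set of finite places ramified in $F$ or for $\Pi$; it contains $S$. We prescribe $\alpha$ on the maximal compact subgroup of $\U(1)(\A)$ as follows. At the real places it is $u^a$. At $v\in T\setminus S$ it is so ramified that the parameter of $\Pi\alpha$ has no inertia invariants above $v$. At the places of $S$ we use ($*$) to arrange that $\prod_{v\in T}\eps(\Pi_v\alpha_v)=1$. At one further split place, of large norm, we take a tame character of order greater than $n$, chosen so that the product of all these characters is trivial on the roots of unity of $F$. Elsewhere we take the trivial character. The roots of unity are the only rational points of the compact subgroup, so this prescription extends to a character $\alpha$ of $[\U(1)]$.

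We construct $\alpha'$ in the same way, with $\alpha'_v=\alpha_v^{-1}$ on the compact subgroups at $v\in T\setminus S$, and with
$$\eps(\Pi_v^\vee\alpha'_v)=-\eps(\Pi_v\alpha_v),\qquad v\in S.$$
As $S$ has even cardinality, both $\Pi\alpha$ and $\Pi^\vee\alpha'$ have root number $1$. A square integrable representation whose parameter has inertia invariants is an unramified twist of the Steinberg representation. So, $a$ being large, both parameters satisfy the hypotheses of Theorem~\ref{thm:nonvanishing}. After multiplying $\alpha$ and $\alpha'$ by characters that are trivial at all nonsplit places, we obtain condition (2) of Definition~\ref{def:link}.

Since $\eps(\Pi\alpha)=1$, there is a space $W$ with the signatures of $V$ such that $\eps(V_v)\eps(W_v)=\eps(\Pi_v\alpha_v)$ for all $v$. Then also $\eps(V'_v)\eps(W_v)=\eps(\Pi_v^\vee\alpha'_v)$ for all $v$. Define $\sigma_v$ by $\pi_v\alpha_v\leftrightarrow\sigma_v$. We must check that $\pi_v'^\vee\alpha'_v\leftrightarrow\sigma_v^\vee\alpha_v\alpha'_v$.

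At split places this is Theorem~\ref{thm:local}(2). At $v\in S$ it follows from Theorem~\ref{thm:local}(4), because the packet of $\Pi_v^\vee\alpha'_v$ on $\U(W_v)$ has one member. At the remaining finite places $\alpha'_v=\alpha_v^{-1}$. The complex conjugate of $\omega_{V_v,W_v}$ is $\omega_{-V_v,W_v}=\omega_{V'_v,W_v}$, so the required relation is the complex conjugate of $\pi_v\alpha_v\leftrightarrow\sigma_v$. Thus $(W,\alpha,\alpha')$ is a link.
\end{proof}

\begin{corollary}
Suppose in addition that $\xi$ is trivial. Let $K$ and $K'$ be neat levels at which $\pi_f$ and $\pi'_f$ have invariant vectors. Then the isomorphism of Theorem~\ref{thm:JL} is induced by an $L$-linear combination of Hodge classes in
$$H^{2d}(X_K\times X'_{K'},\QQ(d)),$$
each of which is fixed by $\Gal(\overline\QQ/E_1)$ in $\ell$-adic cohomology for every $\ell$.
\end{corollary}
\begin{proof}
Hecke idempotents exhibit $M(\pi)$ and $M(\pi')$ as direct summands of $H^d(X_K,L)$ and $H^d(X'_{K'},L)$. Extend the isomorphism by zero, apply Poincar\'e duality and the K\"unneth formula, and expand the resulting class in a $\QQ$-basis of $L$.
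\end{proof}

\end{document}
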